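\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{question*}{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\prob}{\mathbb P}
\newcommand{\B}{\mathbb B}
\newcommand{\T}{\mathbb T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\epsilon}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\sm}{\mathsf m}

\begin{document}
\title{On the Arrhenius Law for Spherical Spin Glass Dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

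\begin{abstract}
We determine the exponential rate of the relaxation time for the Langevin dynamics of the spherical $p$-spin glass, $p\ge3$, at every inverse temperature below the stochastic localization threshold. The rate is the height of the Thouless--Anderson--Palmer (TAP) barrier around the ground state. In the same range we find the whole exponentially small spectrum: at the exponential scale, the eigenvalues below $e^{-aN}$ are as numerous as the critical points whose barrier exceeds $a$. At all lower temperatures we identify the rate to leading order as $p\to\infty$. The main step is a classification of locally stationary measures, which shows that the dynamics reaches a TAP state from every initial condition.
\end{abstract}
\maketitle

\section{Introduction}

Glassy systems relax slowly because they are caught in metastable states. The basic quantitative principle about such states is Arrhenius's law: the time needed to leave one is the exponential of the free energy barrier around it. For a diffusion in a fixed potential at vanishing temperature this is a theorem, and it describes all of the small eigenvalues of the generator \cite{HKS,BGK}. In a spin glass the temperature is fixed, the dimension diverges, and there are exponentially many states and passes between them, so it is not clear that any one barrier governs relaxation. We prove here an Arrhenius law, with an explicit barrier, for the \emph{spherical $p$-spin glass}.

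Let $\cS=S^{N-1}(\sqrt N)$, with normalized volume $dV$, covariant gradient $\nabla_\cS$ and Laplacian $\Delta_\cS$. For $p\geq3$ and a tensor $J$ of i.i.d.\ standard Gaussians, set
\[
H(x)=H_J(x)=N^{-(p-1)/2}\sum_{i_1,\dots,i_p=1}^NJ_{i_1\dots i_p}x_{i_1}\cdots x_{i_p},\qquad x\in\R^N .
\]
The \emph{Gibbs measure} is $d\pi=Z^{-1}e^{\beta H}dV$. The \emph{Langevin dynamics} is the semigroup $P_t$ generated by
\[
\mathcal L=\Delta_\cS+\beta\,\nabla_\cS H\cdot\nabla_\cS ,
\]
and $0=\lambda_0<\lambda_1\le\lambda_2\le\dots$ are the eigenvalues of $-\mathcal L$. These conventions differ from those of \cite{GJ} by the sign of $H$ and a factor of $2$, which affect none of our statements.

In the physics literature, metastable states are identified with local maxima of the TAP free energy \cite{KPV}. These appear at an inverse temperature $\beta_{BBM}$ found by Barrat, Burioni and M\'ezard \cite{BBM}. Their lifetimes have been estimated through free energy barriers \cite{FP} and instantons \cite{LI}, and Biroli and Kurchan \cite{BK} argued that they can be counted by counting small eigenvalues of $-\mathcal L$.

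The rigorous study of $\lambda_1$ began with Gheissari and Jagannath \cite{GJ}. They showed that it is of order one for small $\beta$ and lies between $e^{-c_2N}$ and $e^{-c_1N}$ for large $\beta$, with constants that do not match. Ben Arous and Jagannath extended the slow phase \cite{BJ18}, eventually to all $\beta>\beta_{BBM}$ when $p\ge4$ \cite{BJ24}. Badiei Khuzani \cite{Bad} recently gave explicit lower bounds on the rate at low temperature and left a matching bound open; see \cite{KW} for Ising spins. These lower bounds come from exhibiting a bottleneck. To identify the rate one must also show that there is no worse bottleneck anywhere on the sphere. To our knowledge this had been done for the random energy model \cite{FIKP}, but for no $p$-spin model with $p\geq 3$.

A different line of work uses stochastic localization \cite{Eld,CE,EMS}. Below a threshold $\beta_{SL}>\beta_{BBM}$, it yields sampling algorithms \cite{HMP} and weak Poincar\'e inequalities \cite{HMRW}. Those results discard a set of small Gibbs mass, which contains the metastable states and so determines $\lambda_1$. For the Sherrington--Kirkpatrick model, a spectral gap of order one was recently obtained in the whole high temperature phase \cite{OAI}.

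\subsection{Statement of Main Results.}
Write $\|x\|=|x|/\sqrt N$ and $\xi(q)=\beta^2q^p$. The TAP free energy is defined on $\B=\{m:\|m\|<1\}$ by
\[
F(m)=\beta H(m)+Nf(\|m\|^2),\qquad f(q)=\tfrac12\log(1-q)+\tfrac12\big[\xi(1)-\xi(q)-(1-q)\xi'(q)\big].
\]
If $\sigma\in\cS$ and $H(\sigma)=NE$, then $F(r\sigma)=N\phi_E(r)$, where $\phi_E(r)=\beta Er^p+f(r^2)$. The \emph{barrier} at energy $E$ is
\[
\Gamma(E)=\max_{0\le r\le r'<1}\big[\phi_E(r')-\phi_E(r)\big].
\]
To make it explicit, put $E_\infty=2\sqrt{(p-1)/p}$ and
\[
w(r)=\beta\sqrt{p(p-1)}\,r^{p-2}(1-r^2),\qquad
\beta_{SL}=\frac12\sqrt{\frac{p}{p-1}}\Big(\frac p{p-2}\Big)^{(p-2)/2}.
\]
On $[0,1]$ the function $w$ is unimodal with maximum $\beta/\beta_{SL}$, and
\[
\phi_E'(r)=-\frac r{1-r^2}\Big(1+w(r)^2-\frac{2E}{E_\infty}w(r)\Big).
\]
Thus for $\beta<\beta_{SL}$ there are two cases. Either $\phi_E'<0$ on $(0,1)$ and $\Gamma(E)=0$, or $\phi'_E$ has zeros $r_-\le r_+$ in $(0,1)$, is positive exactly between them, and $\Gamma(E)=\phi_E(r_+)-\phi_E(r_-)$. The second case requires $E>E_\infty$. The function $\Gamma$ is continuous, and strictly increasing where it is positive.

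With $\mu_{sc}$ the semicircle law on $[-2,2]$, the \emph{complexity} of \cite{ABC} is
\[
\Theta(E)=\tfrac12+\tfrac12\log(p-1)-\tfrac12E^2+\int\log\big|2E/E_\infty-s\big|\,d\mu_{sc}(s).
\]
It is strictly decreasing on $[E_\infty,\infty)$, where its zero is the ground state energy $E_0$. One has $\Gamma(E_0)>0$ exactly when
\[
\beta>\beta_{BBM}=\beta_{SL}\,\big(E_0-\sqrt{E_0^2-E_\infty^2}\big)/E_\infty .
\]

\begin{thm}\label{thm:main}
Let $p\ge3$ and $0<\beta<\beta_{SL}$. The following limits hold in probability.
\begin{enumerate}
\item $-\frac1N\log\lambda_1\to\Gamma(E_0)$.
\item If $0<a<\Gamma(E_0)$ and $E_a$ solves $\Gamma(E_a)=a$, then
\[
\frac1N\log\#\{k:\lambda_k\le e^{-aN}\}\to\Theta(E_a).
\]
\end{enumerate}
\end{thm}

For $p=3$, $\beta_{BBM}\approx0.89$ and $\beta_{SL}\approx1.06$. As $p\to\infty$, $\beta_{BBM}\to0$ and $\beta_{SL}\to e/2$. The next result also covers all lower temperatures.

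\begin{thm}\label{thm:low}
For all $p\geq3$, $\beta>0$ and $\eps>0$, with probability tending to $1$,
\[
-\tfrac1N\log\lambda_1\le\beta E_0+\eps .
\]
There are absolute constants $C,p_0$ such that for $p\ge p_0$ and $\beta>0$, with probability tending to $1$,
\[
-\tfrac1N\log\lambda_1\ge\beta E_0-C\beta\sqrt{\log\log p}-C\log\log p .
\]
\end{thm}

Since $E_0\sim\sqrt{\log p}$, the ratio of the two bounds tends to $1$ as $p\to\infty$, uniformly in $\beta\ge1$.

\begin{rem}
By (S3) below, the worst-case total variation mixing time lies between $c/\lambda_1$ and $1+CN/\lambda_1$. It therefore has the same exponential rate as $1/\lambda_1$.
\end{rem}

Theorem~\ref{thm:main} rests on a description of every place where the dynamics can rest. For $y\in\R^N$ let $d\pi_y=Z(y)^{-1}e^{\beta H+y\cdot x}dV$. For a probability measure $\nu$ on $\cS$, let $m(\nu)$ be its mean and $C_P(\nu)$ its Poincar\'e constant. Define its free energy and its Fisher information by
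\[
\cF(\nu)=\frac1N\Big(\beta\int H\,d\nu-\KL(\nu|dV)\Big),\qquad
I_y(\nu)=\int\Big\|\nabla_\cS\log\frac{d\nu}{d\pi_y}\Big\|^2d\nu .
\]
Let $W$ be the quadratic Wasserstein distance for $\|\cdot\|$. A \emph{state} is a sequence of pairs $(y,\nu)$, indexed by infinitely many $N$, in which $\nu$ has a smooth positive density and
\[
\|y\|=O(1),\qquad C_P(\nu)=o(N),\qquad I_y(\nu)\to0 .
\]
The last condition is local stationarity in the sense of \cite{LMRRW}. The pair $(y,\nu)$ may depend on $J$ arbitrarily. From any starting point, the law of the dynamics at a suitable time $T\le\sqrt{\log N}$ is a state with $y=0$.

\begin{thm}\label{thm:states}
Let $\beta<\beta_{SL}$. Almost surely, every state $(y,\nu)$, with $m=m(\nu)$, satisfies
\[
\limsup\|m\|<1,\qquad\|\nabla F(m)+y\|\to0,\qquad\cF(\nu)-F(m)/N\to0 .
\]
If $(y',\nu')$ is another state and $\|m(\nu')-m\|\to0$, then $W(\nu,\nu')\to0$.
\end{thm}

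We prove this by downward induction on $\|m\|$, using a short stretch of stochastic localization at each step. We then show that the dynamics started on the ray through a critical point stays on that ray. Just inside $r_-$ it flows to the paramagnet and just outside it flows to $r_+$. Reversing the second trajectory gives an escape route of cost $\Gamma(E)$.

Several ingredients have precedents. The bottlenecks that we use are the bands around critical points of \cite{SubG,BJ24}. Uniform TAP and Hessian estimates like Lemmas~\ref{lem:hess}, \ref{lem:upper} and \ref{lem:lower} appear in \cite{SubF,SubH,Bel}, and approximate critical points are controlled through Kac--Rice bounds in \cite{HS}. The computation in Step~4 of Section~\ref{sec:class} is a local form of the entropic stability argument of \cite{CE}. The inverse TAP Hessian plays a similar role in \cite{DLSS}. The use of the Borsuk--Ulam theorem in Lemma~\ref{lem:BU} goes back to Gromov \cite{Gro}.

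\subsection*{Phase Boundaries in $\beta$.}
In \cite{GJ}, $\beta_{dyn}$ denotes the infimum of those $\beta$ at which $\lambda_1$ is exponentially small. Theorem~\ref{thm:main} shows that $\beta_{dyn}=\beta_{BBM}$ for every $p\ge3$. For $\beta\le\beta_{BBM}$ our argument gives only $\lambda_1=e^{o(N)}$. For fixed $p$ and $\beta>\beta_{SL}$ it does not give the exact rate, because the escape route then crosses a region where $w>1$ and Lemma~\ref{lem:concave} fails.

\begin{question*}
Up to which $\beta$ is the rate equal to $\Gamma(E_0)$, and what replaces this value in the shattered phase?
\end{question*}

\section{Preliminaries}

\subsubsection*{Notation}
We write $|\cdot|$ for the Euclidean norm of vectors and tensors, $(x,y)=x\cdot y/N$, and $\nabla$ for the Euclidean gradient. Distances between vectors are measured in $\|\cdot\|$ unless we speak of Lipschitz constants, which are Euclidean. The closed ball of radius $\eta$ about $m$ is $\B(m,\eta)$, and $Z[\Omega]=\int_\Omega e^{\beta H}dV$. Constants may depend on $p$ and $\beta$. ``With high probability'' (w.h.p.) means with probability tending to $1$.

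The disorder for all $N$ is realized on one probability space. The almost sure statements below hold on a single event, and we fix a realization in it unless we say otherwise. We pass to subsequences freely. A statement valid for all deterministic sequences also holds in probability for random sequences that satisfy its hypotheses in probability, since otherwise one could select a deterministic counterexample.

\subsection{Regularity of $H$.}
By \cite{ABC,Sub} and Gaussian concentration, $\max_\cS|H|/N\to E_0$ almost surely. Hence $J$ eventually lies in the symmetric convex set
\[
\cK=\{G:\max_\cS|H_G|\le(E_0+1)N\}.
\]
By polarization, $\|\nabla^jH_G(x)\|_\op\le CN^{1-j/2}$ for $G\in\cK$, $\|x\|\le1$ and $j\geq1$.

For $\sigma\in\cS$, let $\T_\sigma$ be the space of tensors $G$ with $\nabla H_G(\sigma)=0$. For such $G$, both $H_G$ and $\nabla H_G$ vanish on the line $\R\sigma$. The orthogonal projection $J^\sigma$ of $J$ onto $\T_\sigma$ is a standard Gaussian in $\T_\sigma$, independent of $\nabla H(\sigma)$. With $s=(x,\sigma)$,
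\begin{equation}\label{eq:decomp}
H(x)=H_{J^\sigma}(x)+s^pH(\sigma)+s^{p-1}\nabla_\cS H(\sigma)\cdot x .
\end{equation}
For $u,u'\perp\sigma$, the covariance of $H_{J^\sigma}$ at $s\sigma+u$ and $s'\sigma+u'$ is
\begin{equation}\label{eq:cov}
N\big[(ss'+(u,u'))^p-(ss')^p-p(ss')^{p-1}(u,u')\big].
\end{equation}
By Anderson's inequality, $\prob(J^\sigma\in\cK)\to1$. Call a family of Borel sets $\mathcal G_\sigma\subset\T_\sigma$ \emph{likely} if $\liminf_N\inf_\sigma\prob(J^\sigma\in\mathcal G_\sigma)>0$. The next two lemmas turn statements about a typical direction into statements about all directions. We apply the first to countably many families.

\begin{lem}\label{lem:transfer}
Let $(\mathcal G_\sigma)$ be likely and $\eps>0$. There is a constant $L_\eps$ such that, almost surely for large $N$, every point of $\cS$ is within $\eps$ of some $\sigma\in\cS$ for which
\[
J=G+R,\qquad G\in\mathcal G_\sigma\cap\cK,\qquad|R|\le L_\eps\sqrt N .
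\]
\end{lem}
\begin{proof}
Take an $\eps$-net of size at most $(3/\eps)^N$. By Gaussian isoperimetry, for large $N$ the probability that $J^\sigma$ is farther than $L\sqrt N$ from $\mathcal G_\sigma\cap\cK$ is at most $e^{-L^2N/4}$. Apply a union bound and the Borel--Cantelli lemma, and note that $|J-J^\sigma|\le C\sqrt N$ on $\cK$.
\end{proof}

\begin{lem}\label{lem:invisible}
Let $x$ be random and $m$ deterministic, with $\|x\|,\|m\|\le1$, and put $\gamma=N^{-1}\|\E(x-m)(x-m)^T\|_\op$. For every tensor $R$,
\[
\E\big(H_R(x)-H_R(m)\big)^2\le p^2N\gamma|R|^2,\qquad\E|\nabla H_R(x)-\nabla H_R(m)|^2\le p^4\gamma|R|^2 .
\]
\end{lem}
\begin{proof}
Let $\bar x=x/\sqrt N$ and $\bar m=m/\sqrt N$. The tensor $\bar x^{\otimes j}-\bar m^{\otimes j}$ is a sum of $j$ terms. Up to the order of the factors, each has the form $(\bar x-\bar m)\otimes u$ with $|u|\le1$. As $uu^T\preceq1$, each has second moment matrix $\preceq\gamma$. Hence $\E\langle A,\bar x^{\otimes j}-\bar m^{\otimes j}\rangle^2\le j^2\gamma|A|^2$ for every $A$. Use this with $j=p$ for $R$, and with $j=p-1$ for the slices of its symmetrization.
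\end{proof}

\begin{lem}\label{lem:hess}
Let $A(\sigma)=\nabla^2H(\sigma)/\sqrt{p(p-1)}$. For each $\eps>0$ there is $k$ such that, almost surely for large $N$ and all $\sigma\in\cS$, we can write $A(\sigma)=A_0+A_1+A_2$ with symmetric matrices as follows: $\|A_0\|_\op\le2+\eps$, the spectral distribution of $A_0$ is within L\'evy distance $\eps$ of $\mu_{sc}$, $\operatorname{rank}A_1\le k$, and $\|A_2\|_\op\le\eps$.
\end{lem}
\begin{proof}
For $G=J^\sigma$, the matrix $\nabla^2H_G(\sigma)/\sqrt{p(p-1)}$ is a GOE matrix on $\sigma^\perp$. So the $G$ for which it can serve as $A_0$ form a likely family. Apply Lemma~\ref{lem:transfer} with mesh $\eps'\ll\eps$. The matrix $\nabla^2H_R(\sigma)$ has Frobenius norm at most $CL_{\eps'}$, so boundedly many of its eigenvalues exceed $\eps/2$ in modulus. Moving off the net costs $C\eps'$ in operator norm.
\end{proof}

\subsection{Previous Results}
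We use one deep fact about the landscape. By \cite[Theorem 2.8]{ABC} and \cite[Corollary 2]{Sub}, for $E\in(E_\infty,E_0)$,
\begin{equation}\label{eq:subag}
\tfrac1N\log\#\{\sigma\in\cS:\nabla_\cS H(\sigma)=0,\ H(\sigma)>NE\}\to\Theta(E)\quad\text{in probability.}
\end{equation}

We also use standard consequences of a curvature lower bound \cite{BGL,OV}. Let $U$ be smooth on $\cS$ with $\nabla_\cS^2U\preceq K$, where $K\geq0$. In the following list $P_t$ is generated by $\Delta_\cS+\nabla_\cS U\cdot\nabla_\cS$, $\varpi\propto e^UdV$, $I$ is the Fisher information relative to $\varpi$ (normalized like $I_y$), and $C$ depends only on $K$.
\begin{enumerate}
\item[(S1)] $|\nabla_\cS P_tg|\le e^{Kt}P_t|\nabla_\cS g|$, \ $I(\nu P_t)\le e^{2Kt}I(\nu)$, \ and $C_P(\nu P_t)\le e^{Ct}(C_P(\nu)+1)$, where $C_P(\delta_x)=0$.
\item[(S2)] $\frac d{dt}\KL(\nu P_t|\varpi)=-NI(\nu P_t)$ and $W(\nu,\nu P_t)\le\int_0^tI(\nu P_s)^{1/2}ds$.
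\item[(S3)] (Harnack inequality) $\nu P_1\le e^{CN}\varpi$.
\item[(S4)] (HWI inequality) $\KL(\nu|\varpi)\le CN\big(W(\nu,\varpi)I(\nu)^{1/2}+W(\nu,\varpi)^2\big)$.
\item[(S5)] (Reverse log-Sobolev inequality) $|\nabla_\cS\sqrt{-\log P_tg}|\le C$ for $0\le g\le1$ and $t\ge1$.
\end{enumerate}
By (S1)--(S3), $\sum_{T\ge2}I(\nu P_T)\le C$. This gives:
\begin{enumerate}
\item[(S6)] For $\bar T\geq2$ there is an integer $2\le T\le\bar T$ with $I(\nu P_T)\le C/\bar T$. If $\nu$ and $U$ are random, the same bound holds in expectation for a deterministic $T$.
\end{enumerate}
We write $P^y_t$ for the semigroup with $U=\beta H+y\cdot x$. Since $\KL(\nu|\pi_y)/N=\log Z(y)/N-\cF(\nu)-(y,m(\nu))$, the quantity $\cF(\nu)+(y,m(\nu))$ increases along $P_t^y$ at rate $I_y$. Applying (S4) with $U=0$ gives
\begin{equation}\label{eq:UI}
|\cF(\nu)|\le C\big(1+\|y\|+I_y(\nu)^{1/2}\big).
\end{equation}

Finally, let $\Pi_x=1-xx^T/N$. The diffusion with potential $U$ solves
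\[
dX=\big(\Pi_Xb(X)-\tfrac{N-1}NX\big)dt+\sqrt2\,\Pi_XdB,\qquad b=\nabla U.
\]
Drive two such diffusions by the same $B$. Since $|\Pi_x-\Pi_{x'}|^2\le2\|x-x'\|^2$, It\^o's formula gives, for $N\ge3$,
\begin{equation}\label{eq:couple}
\frac d{dt}\E\|X_t-X_t'\|^2\le2\,\E\big(X_t-X_t',\ \Pi_{X_t}b(X_t)-\Pi_{X'_t}b'(X'_t)\big).
\end{equation}
In particular, for bounded $\|y\|$, the mean of $\delta_xP_t^y$ is an $e^{C(t+1)}$-Lipschitz function of $(x,y)$.

\section{Free Energy Estimates}

\subsection{Uniform TAP Bounds}
Let $v(s)=f(s^2)-\frac12\log(1-s^2)$. By \eqref{eq:cov}, $\beta H_{J^\sigma}(x)$ has variance $2Nv(s)$, where $s=(x,\sigma)$. Under $dV$ the density of $s$ is proportional to $(1-s^2)^{(N-3)/2}$. Therefore
\begin{equation}\label{eq:Y}
Y_\sigma(G)=\int e^{\beta H_G(x)-Nv(s)}(1-s^2)^{-(N-3)/2}dV(x)\qquad\text{satisfies}\qquad\E Y_\sigma(J^\sigma)\le N .
\end{equation}

\begin{lem}\label{lem:upper}
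If $\|\Cov\nu\|_\op=o(N)$ and $m=m(\nu)$ has $\limsup\|m\|<1$, then $\cF(\nu)\le F(m)/N+o(1)$.
\end{lem}
\begin{proof}
The family $\{Y_\sigma\le N^2\}$ is likely. Apply Lemma~\ref{lem:transfer} at the point $m/\|m\|$, or at any point if $m=0$. By the Gibbs variational principle,
\[
\beta\int H_G\,d\nu-\KL(\nu|dV)\le\log Y_\sigma(G)+\int\Big[Nv(s)+\frac{N-3}2\log(1-s^2)\Big]d\nu .
\]
Under $\nu$, $s$ has mean $\|m\|+O(\eps)$ and variance $o(1)$. Using Jensen's inequality for the logarithm, the right side is at most $N(f(\|m\|^2)+O(\eps)+o(1))$. By Lemma~\ref{lem:invisible}, $\int H_R\,d\nu=H_R(m)+o(N)$. Also $H_R(m)=H(m)+O(\eps N)$, because $G\in\cK$ and $H_G$ vanishes on $\R\sigma$. Let $\eps\to0$.
\end{proof}

\begin{lem}\label{lem:lower}
There is $q_0<1$ such that, if $\|m\|^2\ge q_0$, $\limsup\|m\|<1$ and $\|y\|=O(1)$, then $\log Z(y)\ge F(m)+y\cdot m-o(N)$.
\end{lem}
\begin{proof}
Choose $q_0$ with $\xi''(1)(1-q_0)^2\le\frac12$, and fix a rational $r$ with $q=r^2\in[q_0,1)$. Write the points of the slice $\cS(\sigma,r)=\{x\in\cS:(x,\sigma)=r\}$ as $r\sigma+\sqrt{1-q}\,\tau$. Let $Z_G$ be the average of $e^{\beta H_G}$ over the slice, and let $\langle\cdot\rangle$ denote the associated Gibbs average. For $G=J^\sigma$ we have $\E Z_G=e^{Nv(r)}$.

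By \eqref{eq:cov} and Taylor's theorem, the covariance of $\beta H_G$ at two points of the slice is at most $Nt^2/4$, where $t=(\tau,\tau')$. Under the uniform measure, $t$ is sub-Gaussian with variance $1/(N-1)$. Hence $\E[Z_G^2\langle1+Nt^2\rangle]\le Ce^{2Nv(r)}$. By the Paley--Zygmund and Markov inequalities, the $G$ with $Z_G\ge e^{Nv(r)}/2$ and $\langle t^2\rangle\le C'/N$ form a likely family.

For such $G$, the matrix $\langle(x-r\sigma)(x-r\sigma)^T\rangle$ has Frobenius norm $O(\sqrt N)$. Take $\sigma,G,R$ from Lemma~\ref{lem:transfer} at $m/\|m\|$. By Jensen's inequality and Lemma~\ref{lem:invisible}, the logarithm of the slice average of $e^{\beta H+y\cdot x}$ is at least
\[
\log Z_G+\langle\beta H_R(x)+y\cdot x\rangle\ge Nv(r)+\beta H(r\sigma)+y\cdot r\sigma-o(N).
\]
Thickening the slice to a band of width $1/N$ gives $\log Z(y)\ge F(r\sigma)+y\cdot r\sigma-o(N)$. We can take $r\sigma$ arbitrarily close to $m$.
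\end{proof}

\subsection{The Shape of the TAP Free Energy}
In this subsection and in Section~\ref{sec:states} we assume $\beta<\beta_{SL}$.

\begin{lem}\label{lem:concave}
There are constants $\kappa,\eta,L,k>0$ such that the following holds for large $N$. For each $m\in\B$ there is an orthogonal projection $Q$ of rank at most $k$ such that
\[
\tilde F=F-\tfrac L2|Q(\cdot-m)|^2\quad\text{satisfies}\quad\nabla^2\tilde F\preceq-\kappa\ \text{ on }\B(m,\eta)\cap\B .
\]
Moreover, uniformly over $m$ and over $m'\in\B(m,\eta)$ with $\|m'\|$ bounded away from $1$,
\begin{equation}\label{eq:trace}
\tfrac1N\tr\big(-\nabla^2\tilde F(m')\big)^{-1}=1-\|m'\|^2+o(1).
\end{equation}
\end{lem}
\begin{proof}
Let $q=\|m\|^2$ and $\zeta=-2f'(q)=\frac1{1-q}+(1-q)\xi''(q)$. By homogeneity,
\[
\nabla^2F(m)=\sqrt{\xi''(q)}\,A(m/\|m\|)-\zeta+4f''(q)mm^T/N .
\]
With $w=w(\sqrt q)=(1-q)\sqrt{\xi''(q)}$,
\[
\zeta-2\sqrt{\xi''(q)}=(1-w)^2/(1-q)\ge(1-\beta/\beta_{SL})^2=:4\kappa .
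\]
For $q$ near $1$, $\zeta$ is large and $f''<0$, so $\nabla^2F\preceq-\kappa$ and we can take $Q=0$. Otherwise, apply Lemma~\ref{lem:hess} with small $\eps$ and let $Q$ project onto the span of $m$ and the range of $A_1$. Then $\nabla^2F(m)\preceq-3\kappa+LQ$, and the bound on third derivatives gives the first claim.

By Lemma~\ref{lem:hess} and interlacing, the spectral distribution of $-\nabla^2\tilde F(m')$ approaches the law of $\zeta-\sqrt{\xi''}s$, where $s\sim\mu_{sc}$ and now $q=\|m'\|^2$. The spectrum lies in $[\kappa,\infty)$. So \eqref{eq:trace} follows from the identity $\int(w+w^{-1}-s)^{-1}d\mu_{sc}(s)=w$, valid for $0<w<1$.
\end{proof}

Call a random vector $n$ \emph{concentrated} if $\Var g(n)=o(N)$ uniformly over $1$-Lipschitz $g:\R^N\to\R$. Such a vector is usually far from its mean. The next lemma shows that this cannot happen if it nearly solves the TAP equation.

\begin{lem}\label{lem:rigid}
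Fix $0<\rho\le\kappa\eta/8$. Let $n\in\B$ be concentrated, and suppose that $\|\nabla F(n)+y\|\le\rho$ w.h.p.\ for a deterministic $y$. Then $\|n-\E n\|\le17\rho/\kappa$ w.h.p.
\end{lem}
\begin{proof}
Let $S=\{m\in\B:\|\nabla F(m)+y\|\le\rho\}$ and $h=4\rho/\kappa\le\eta/2$. Let $\mathcal N$ be a maximal $h$-separated subset of $S$. For $c,c'\in S\cap\B(m,\eta)$, strong concavity of $\tilde F$ gives
\[
\kappa\|c-c'\|\le2\rho+L\|Q(c-c')\| .
\]
So distinct points of $\mathcal N\cap\B(m,\eta)$ have $Q$-images at distance at least $2\rho/L$. These images lie in a ball of dimension at most $k$, so there are $O(1)$ such points.

Put $g_c(m)=(2-\|m-c\|/h)_+$ for $c\in\mathcal N$. For any signs, $\sum_c\pm g_c$ is $O(N^{-1/2})$-Lipschitz on $S$. Extend it to $\R^N$ with the same Lipschitz constant. Its value at $n$ then has variance $o(1)$. Averaging over the signs, we get for an independent copy $n'$ that
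\[
\E\Big[\sum_c\big(g_c(n)-g_c(n')\big)^2;\ n,n'\in S\Big]\to0 .
\]
The sum is at least $1$ when $\|n-n'\|\ge4h$. Hence $\|n-n'\|<4h$ w.h.p., and the claim follows by averaging over $n'$.
\end{proof}

\subsection{Counting Critical Points}
The covariant Hessian of $H$ at $\sigma$ is $D(\sigma)=\nabla^2H(\sigma)|_{\sigma^\perp}-pH(\sigma)/N$. Let
\[
\Lambda(E)=\tfrac12\log(p(p-1))+\int\log|2E/E_\infty-s|\,d\mu_{sc}(s).
\]
Recall that $H(\sigma)\sim\mathsf N(0,N)$ and $\nabla_\cS H(\sigma)\sim\mathsf N(0,p\,\mathrm{Id})$ are independent. The surface area $|\cS|$ satisfies
\begin{equation}\label{eq:KR}
|\cS|\,(2\pi p)^{-(N-1)/2}e^{-NE^2/2}e^{N\Lambda(E)}=e^{N\Theta(E)+o(N)} .
\end{equation}

\begin{lem}\label{lem:approx}
Almost surely the following holds for all $E\in(E_\infty,E_0)$ and $h>0$. Any $h$-separated subset of $\cS$ on which $H\ge NE$ and $\|\nabla_\cS H\|=o(1)$ uniformly has at most $e^{N\Theta(E)+o(N)}$ points.
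\end{lem}
\begin{proof}
Fix a small rational $\eps$. By the pigeonhole principle it suffices to bound the number $M$ of such points with $|H/N-u|\le\eps$, for a fixed rational $u\geq E$. For rational $\rho>0$, let
\[
\Xi=\int\mathbf 1\{H\ge N(u-2\eps)\}\exp\big(-|\nabla_\cS H|^2/2\rho^2\big)dV .
\]
Almost surely, for large $N$, we have $\Xi\le N^2\E\Xi\le N^2e^{-N(u-2\eps)^2/2}(\rho^2/p)^{(N-1)/2}$.

Around each of our points $\sigma$, consider the patch $\{\exp_\sigma z:\|z\|\le2\rho/\sqrt\eps\}$. For $\rho$ small the patches are disjoint and the indicator equals $1$ on them. On a patch, $\|\nabla_\cS H\|\le\|D(\sigma)z\|+C_\eps\rho^2+o(1)$, and the Jacobian of $\exp_\sigma$ is at least $e^{-C_\eps\rho N}$. The Gaussian with covariance $\rho^2(D^2+\eps)^{-1}$ gives mass at least $\frac12$ to $\{\|z\|\le2\rho/\sqrt\eps\}$. So each patch contributes to $\Xi$ at least
\[
|\cS|^{-1}(2\pi\rho^2)^{(N-1)/2}\det(D(\sigma)^2+\eps)^{-1/2}e^{-C_\eps\rho N-o(N)} .
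\]
By Lemma~\ref{lem:hess}, $\frac1{2N}\log\det(D(\sigma)^2+\eps)\le\Lambda(u)+o_\eps(1)$, where $o_\eps(1)\to0$ with $\eps$. Then \eqref{eq:KR} gives $\frac1N\log M\le\Theta(u)+o_\eps(1)+C_\eps\rho+o(1)$. Let $\rho\to0$ and then $\eps\to0$.
\end{proof}

\begin{lem}\label{lem:typical}
Let $E\in(E_\infty,E_0)$ and $\eps>0$. Let $\mathcal B_\sigma\subset\T_\sigma$ be a jointly Borel family with $\prob(J^\sigma\in\mathcal B_\sigma)\le e^{-cN}$. With high probability over $J$, there are at least $e^{N(\Theta(E)-\eps)}$ critical points $\sigma$ of $H|_\cS$ with $E\le H(\sigma)/N\le E+\eps$ and $J^\sigma\notin\mathcal B_\sigma$.
\end{lem}
\begin{proof}
We may decrease $\eps$. By \eqref{eq:subag}, there are $e^{N\Theta(E)+o(N)}$ critical points in this energy window. By Lemma~\ref{lem:hess}, for small $\eps$ all of them w.h.p.\ satisfy $|\det D(\sigma)|\le e^{N(\Lambda(E)+c/2)}$. Consider those that satisfy this bound and have $J^\sigma\in\mathcal B_\sigma$. Since $J^\sigma$ is independent of $\nabla H(\sigma)$, the Kac--Rice formula and \eqref{eq:KR} bound their expected number by $e^{N(\Theta(E)-c/2)+o(N)}$. Apply Markov's inequality.
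\end{proof}

\section{Locally Stationary States}\label{sec:states}

\subsection{Proof of Theorem~\ref{thm:states}}\label{sec:class}
Let $\mathsf P(q_*)$ be the assertion of the theorem for states with $\liminf\|m\|^2\ge q_*$. We prove $\mathsf P(q_1)$ for some $q_1<1$. We then find $\theta>0$ such that $\mathsf P(q_*)$ implies $\mathsf P(q_*-\theta)$ for all $q_*\le q_1$. Every state satisfies $\|\Cov\nu\|_\op\le C_P(\nu)=o(N)$.

\smallskip\noindent\emph{Step 1: states near the sphere.}
Let $(y,\nu)$ be a state and $q=\|m\|^2$. Integrating by parts against $\pi_y$ and using $I_y(\nu)\to0$,
\[
\int\Big[(\Pi_xm,\beta\nabla H(x)+y)-\tfrac{N-1}N(m,x)\Big]d\nu(x)\to0 .
\]
Under $\nu$, both $(m,x)$ and $(y,x)$ have vanishing variance, and $\|\Pi_xm\|^2=q-(m,x)^2$. Hence
\[
(1-q)(m,y)=q+O(\sqrt{1-q})+o(1),
\]
where the implicit constant does not depend on $y$. This shows that $\limsup q<1$. It also shows that $(m,y)$ exceeds any prescribed constant if $\liminf q\ge q_1$ with $q_1\in(q_0,1)$ close enough to $1$.

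For $b=\beta\nabla H+y$ and $x,x'\in\cS$, a direct computation gives
\[
(x-x',\Pi_xb(x)-\Pi_{x'}b(x'))\le\big[K_0-\tfrac12(y,x+x')\big]\|x-x'\|^2,
\]
with $K_0$ independent of $y$. Since $J\in\cK$ and $\int e^{y\cdot x}dV\ge1$, we have $(y,x)\ge-C$ w.h.p.\ under $\pi_y$, again with $C$ independent of $y$. Run $P^y_t$ from $X_0\sim\nu$ and from $X'_0\sim\pi_y$ with the same noise. By (S1) and (S2), $W(\nu,\nu P_t^y)\to0$ for each fixed $t$, so $(y,X_t)=(y,m)+o(1)$ w.h.p. For suitable $q_1$ the bracket above is therefore at most $-1$ w.h.p. Then \eqref{eq:couple} gives $W(\nu,\pi_y)^2\le8e^{-2t}+o(1)$ for every $t$, so $W(\nu,\pi_y)\to0$.

By (S4), $\KL(\nu|\pi_y)=o(N)$. Lemmas~\ref{lem:upper} and \ref{lem:lower} now show that, for all $m'$ in a ball of fixed radius about $m$,
\[
F(m')+y\cdot m'\le\log Z(y)+o(N)=N\cF(\nu)+y\cdot m+o(N)\le F(m)+y\cdot m+o(N).
\]
Taking $m'=m$ gives $\cF(\nu)=F(m)/N+o(1)$. Since $\nabla^2F$ is bounded near $m$, we also get $\|\nabla F(m)+y\|\to0$. Two such states with $\|m-m(\nu')\|\to0$ thus have $\|y-y'\|\to0$, and the same coupling gives $W(\nu,\nu')\to0$. This proves $\mathsf P(q_1)$.

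\smallskip\noindent\emph{Step 2: localization.}
Decrease $\eta$ so that $\sqrt{q_1}+2\eta<1$. Let $\delta\in(0,\kappa)$ be small, depending only on $p$ and $\beta$, and set $\theta=\delta(1-q_1)^2$. Assume $\mathsf P(q_*)$, and let $(y,\nu)$ be a state with $\lim\|m\|^2\in[q_*-\theta,q_*]$.

Draw $x\sim\nu$ and an independent Brownian motion $B$, and put $y_t=y+tx+B_t$. Given $(y_s)_{s\le t}$, the law of $x$ is $d\nu_t\propto e^{(y_t-y)\cdot x}d\nu$. Let $m_t$ and $\Sigma_t$ be its mean and covariance. We use the standard identities \cite{Eld,CE}
\[
dy_t=m_t\,dt+d\tilde B_t,\qquad dm_t=\Sigma_t\,d\tilde B_t,\qquad\frac d{dt}\E\,\KL(\nu_t|dV)=\frac12\E\tr\Sigma_t,
\]
where $\tilde B$ is a Brownian motion. Here $\tr\Sigma_t=N(1-\|m_t\|^2)$. Thus
\[
\tfrac d{dt}\E\|m_t\|^2=\E|\Sigma_t|^2/N\ge(1-\E\|m_t\|^2)^2,
\]
and so
\begin{equation}\label{eq:progress}
\liminf\E\|m_\delta\|^2\ge q_*,\qquad\int_0^\delta\E|\Sigma_t|^2dt\le N .
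\end{equation}
Put $a_t=\cF(\nu_t)+(y_t,m_t)$. Since $\E(y_t,m_t)=\E(y_t,x)=(y,m)+t$,
\begin{equation}\label{eq:at}
\tfrac d{dt}\E a_t=\tfrac12+\tfrac12\E\|m_t\|^2 .
\end{equation}
The density $d\nu_t/d\pi_{y_t}$ is proportional to $d\nu/d\pi_y$, so $\E I_{y_t}(\nu_t)=I_y(\nu)\to0$. By \eqref{eq:UI}, all the free energies below are bounded in $L^2$, so we may take expectations in statements that hold in probability.

For each $t\le\delta$ we have $y_t\in\B(y,2\sqrt\delta)$ w.h.p. Let $z$ be the projection of $y_\delta$ onto this ball, so that $z=y_\delta$ w.h.p. Define
\[
\mu=\delta_xP^z_T,\qquad n=m(\mu).
\]
Here $T\le\bar T$ is given by (S6), and $\bar T\to\infty$ so slowly that $e^{C\bar T}\big((1+C_P(\nu))/N+I_y(\nu)\big)\to0$ for every $C$. Then $(z,\mu)$ satisfies the definition of a state in probability. The vector $n$ is an $e^{CT}$-Lipschitz function of $(x,B_\delta)$, so it is concentrated.

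We have $\E[\mu\,|\,y_\delta]=\nu_\delta P_T^z$. By (S1), (S2) and the concavity of $\cF$, the following hold in probability:
\begin{equation}\label{eq:children}
W(\nu_\delta,\E[\mu|y_\delta])\to0,\qquad a_\delta\ge\E\big[\cF(\mu)+(y_\delta,n)\,\big|\,y_\delta\big]-o(1).
\end{equation}
In particular $\E[n|y_\delta]=m_\delta+o(1)$ and $\E n=m+o(1)$. By \eqref{eq:progress}, Jensen's inequality and the concentration of $\|n\|$, we have $\|n\|^2\ge q_*-o(1)$ w.h.p. So $\mathsf P(q_*)$ applies, and in probability
\begin{equation}\label{eq:IH}
\|\nabla F(n)+y_\delta\|\to0,\qquad\cF(\mu)-F(n)/N\to0 .
\end{equation}

\smallskip\noindent\emph{Step 3: the mean does not jump.}
By \eqref{eq:IH}, $\|\nabla F(n)+y\|\le3\sqrt\delta$ w.h.p. Lemma~\ref{lem:rigid} gives $\|n-m\|\le C\sqrt\delta$ w.h.p. Up to $o(1)$, each $m_t$ with $t\le\delta$ is a conditional expectation of the bounded vector $n$. Therefore
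\begin{equation}\label{eq:nojump}
\|n-m\|\le C\sqrt\delta\ \text{ and }\ \|m_t-m\|\le C\sqrt\delta\ \text{ w.h.p.},\qquad\|\nabla F(m)+y\|\le C\sqrt\delta .
\end{equation}
The constant depends only on $p$ and $\beta$. For small $\delta$, it follows that $n,m_t\in\B(m,\eta)$ w.h.p. Let $Q$ and $\tilde F$ be given by Lemma~\ref{lem:concave} at $m$. Since $Q$ has bounded rank and both $x$ and $n$ are concentrated,
\begin{equation}\label{eq:Q}
\sup_t\E\|Q(m_t-m)\|^2\to0,\qquad\E\|Q(n-m)\|^2\to0 .
\end{equation}

\smallskip\noindent\emph{Step 4: comparison with a local Legendre transform.}
For $u\in\R^N$ let
\[
\Phi(u)=\max_{m'\in\B(m,\eta)}\big[\tilde F(m')+u\cdot m'\big].
\]
The maximizer $\sm(u)=\nabla\Phi(u)$ is $\kappa^{-1}$-Lipschitz, and $\sm(-\nabla F(m))=m$. By \eqref{eq:nojump}, for small $\delta$ it is interior whenever $\|u-y\|\le2\sqrt\delta$. For such $u$, \eqref{eq:trace} gives
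\[
\tr\nabla^2\Phi(u)=N(1-\|\sm(u)\|^2)+o(N).
\]
Elsewhere $0\le\tr\nabla^2\Phi\le N/\kappa$ almost everywhere. Let
\[
g(t)=\E[\Phi(y_t)/N-a_t],\qquad d(t)=\E\|\sm(y_t)-m_t\|^2 .
\]
It\^o's formula, which extends to $\Phi\in C^{1,1}$ by mollification, and \eqref{eq:at} give
\[
g'(t)=\E\big[(\sm(y_t),m_t)+\tfrac12(1-\|\sm(y_t)\|^2)-\tfrac12-\tfrac12\|m_t\|^2\big]+o(1)=-\tfrac12d(t)+o(1).
\]
Hence, uniformly in $t\le\delta$,
\begin{equation}\label{eq:g}
g(t)=g(\delta)+\frac12\int_t^\delta d(s)\,ds+o(1).
\end{equation}

We first bound $g(\delta)$. By \eqref{eq:IH} and \eqref{eq:Q}, $\|\nabla\tilde F(n)+y_\delta\|\to0$ in probability. So, in probability,
\begin{equation}\label{eq:n}
\|n-\sm(y_\delta)\|\to0,\qquad\cF(\mu)+(y_\delta,n)=\Phi(y_\delta)/N+o(1).
\end{equation}
With \eqref{eq:children}, this gives $g(\delta)\le o(1)$.

Next, when $m_t\in\B(m,\eta)$, strong concavity gives
\begin{equation}\label{eq:gap}
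\frac{\Phi(y_t)}N-a_t\ge\frac\kappa2\|\sm(y_t)-m_t\|^2+\Big[\frac{F(m_t)}N-\cF(\nu_t)\Big]-\frac L2\|Q(m_t-m)\|^2 .
\end{equation}
By \eqref{eq:progress}, $\|\Sigma_t\|_\op/N\to0$ in measure with respect to $dt\otimes d\prob$. By Lemma~\ref{lem:upper}, the negative part of the bracket also tends to $0$ in measure. Integrating \eqref{eq:gap} and using \eqref{eq:Q} and \eqref{eq:g},
\[
\frac\kappa2\int_0^\delta d\le\int_0^\delta g+o(1)\le\frac\delta2\int_0^\delta d+o(1).
\]
As $\delta<\kappa$, we get $\int_0^\delta d\to0$, and so $g(0)\le o(1)$. At $t=0$ the bracket in \eqref{eq:gap} is at least $-o(1)$, by Lemma~\ref{lem:upper}, and the last term vanishes. Thus the bracket and $\|\sm(y)-m\|$ both tend to $0$. Since $\nabla\tilde F(\sm(y))=-y$, we conclude that $\|\nabla F(m)+y\|\to0$ and $\cF(\nu)-F(m)/N\to0$.

\smallskip\noindent\emph{Step 5: uniqueness.}
Let $(y',\nu')$ be a second state with $\|m(\nu')-m\|\to0$. By what we have just proved, $\|y-y'\|\to0$. Steps 2--4 apply to it with the same $\Phi$. The drift $m_t$ is a Lipschitz function of $y_t$ for fixed $N$, so we can drive $y_t$ and $y'_t$ by the same $\tilde B$.

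Since $\int d\to0$, both processes solve $dy=\sm(y)dt+d\tilde B$ up to a vanishing error. Gr\"onwall's inequality gives $\|y_\delta-y'_\delta\|\to0$ in probability. Now draw $x\sim\nu_\delta$ and $x'\sim\nu'_\delta$. By \eqref{eq:n}, $\|n-n'\|\to0$, so $\mathsf P(q_*)$ gives $W(\mu,\mu')\to0$, both in probability. Since $W^2$ is convex, $W(\E\mu,\E\mu')\to0$. By \eqref{eq:children}, $W(\nu,\nu')\to0$. This proves $\mathsf P(q_*-\theta)$ and the theorem. \qed

\smallskip
A diagonal argument makes the uniqueness quantitative. For each bound on the fields there is a function $\omega$, with $\omega(h)\to0$ as $h\to0$, such that any two states obeying that bound satisfy
\begin{equation}\label{eq:modulus}
\limsup\|m(\nu)-m(\nu')\|\le h\quad\Longrightarrow\quad\limsup W(\nu,\nu')\le\omega(h).
\end{equation}

\subsection{Dynamics Along a Ray}
Throughout this subsection, $\sigma\in\cS$ is a sequence, which may depend on $J$, such that
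\begin{equation}\label{eq:crit}
\|\nabla_\cS H(\sigma)\|\to0,\qquad H(\sigma)/N\to E .
\end{equation}

\begin{lem}\label{lem:ray}
Fix a polynomial $u$ and integers $T_0\le T$. Let $X$ start from $dV$ and evolve with potential $\beta H+Nu((x,\sigma))$ until time $T_0$, and with potential $\beta H$ afterwards. Then the distance from $\E X_t$ to $\R\sigma$ tends to $0$, uniformly in $t\le T$.
\end{lem}
\begin{proof}
We first treat a typical direction. Fix a deterministic $\sigma'\in\cS$, a rational $E'$ and a polynomial $u'$ with rational coefficients. For $G\in\T_{\sigma'}\cap\cK$, let $X'$ start from $dV$ and have potential
\[
\beta H_G+\beta NE's^p+Nu'(s)\mathbf 1\{t\le T_0\},\qquad s=(x,\sigma').
\]
Write its mean as $m'_t=r_t\sigma'+m_t^\perp$, with $m^\perp_t\perp\sigma'$. By (S1), $\Cov X'_t\preceq C_T$. Hence
\[
\gamma_t:=N^{-1}\big\|\E(X'_t-r_t\sigma')(X'_t-r_t\sigma')^T\big\|_\op\le C_T/N+\|m_t^\perp\|^2 .
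\]
Let $g_i(s,x)=\E[X'_{t,i}|X'_s=x]$. By (S1), $\sum_i|\nabla_\cS g_i|^2\le C_TN$. By Duhamel's formula, the derivative of $m'_{t,i}$ in a direction $R\in\T_{\sigma'}$ is
\[
\beta\int_0^t\E\big[\nabla H_R(X'_s)\cdot\nabla_\cS g_i(s,X'_s)\big]ds .
\]
As $\nabla H_R(r_s\sigma')=0$, Lemma~\ref{lem:invisible} gives $\E|\nabla H_R(X'_s)|^2\le p^4\gamma_s|R|^2$. By the Cauchy--Schwarz inequality,
\[
\sum_i|\nabla_Gm'_{t,i}|^2\le C_TN\int_0^t\gamma_s\,ds .
\]
Now let $G$ have the law of $J^{\sigma'}$ conditioned on the convex set $\cK$. This law satisfies the Poincar\'e inequality with constant $1$. It is invariant under orthogonal maps fixing $\sigma'$, so $\E_Gm_t^\perp=0$. Therefore
\[
\E_G\|m_t^\perp\|^2\le C_T\int_0^t\big(N^{-1}+\E_G\|m^\perp_s\|^2\big)ds,
\]
and Gr\"onwall's inequality gives $\E_G\|m_t^\perp\|^2\le C_T/N$. So the $G$ with $\int_0^T\|m^\perp_t\|^2dt\le N^{-1/2}$ form a likely family.

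Take $E'$ and $u'$ within $\eps$ of $E$ and $u$, and apply Lemma~\ref{lem:transfer} at $\sigma$. We obtain $\sigma'$ within $\eps$ of $\sigma$, and $G$ as above, such that
\[
H=H_G+NE'(x,\sigma')^p+H_{R'},\qquad|R'|\le(L_\eps+C)\sqrt N .
\]
By \eqref{eq:crit}, $\|\nabla H_{R'}\|\le C\eps+o(1)$ on $\R\sigma'\cap\B$. By Lemma~\ref{lem:invisible}, the drifts of $X$ and $X'$, both evaluated at $X'_t$, differ in mean square by at most $C\eps^2+C_\eps\gamma_t+o(1)$. The Lipschitz constant of the drift of $X$ does not depend on $\eps$. So \eqref{eq:couple} gives $\sup_{t\le T}\E\|X_t-X'_t\|^2\le C_T\eps^2+o(1)$. The means are Lipschitz in time, so $\sup_{t\le T}\|m^\perp_t\|\to0$. Let $\eps\to0$.
\end{proof}

\begin{prop}\label{prop:ray}
Assume \eqref{eq:crit}. For each $a\in[0,1)$ there is a state $(y^a,\nu^a)$ with mean $a\sigma+o(1)$, and $\cF(\nu^a)\to\phi_E(a)$. Suppose that $\phi_E'$ has zeros $r_-\le r_+$ in $(0,1)$ and that $a\in(0,r_+)\setminus\{r_-\}$. Then there are integers $T\le\sqrt{\log N}$ such that $(0,\nu^aP_T)$ is a state. Its mean is $o(1)$ if $a<r_-$, and $r_+\sigma+o(1)$ if $a>r_-$.
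\end{prop}
\begin{proof}
Choose $\ell>\sup_{(-1,1)}\phi_E''$, put $b=a-\phi_E'(a)/\ell$, and let $u(s)=-\frac\ell2(s-b)^2$. The conclusion of Lemma~\ref{lem:ray} holds uniformly over integer times up to $2\bar T$, provided $\bar T\to\infty$ slowly enough. We may assume $\bar T\le\sqrt{\log N}$.

Choose $T_0\le\bar T$ by (S6) for the potential $\beta H+Nu((x,\sigma))$, and let $\nu^a$ be the law of $X_{T_0}$. By (S1), $C_P(\nu^a)=o(N)$. Its mean is $r\sigma+o(1)$ for some $r$, and $(x,\sigma)-r$ tends to $0$ in $L^2(\nu^a)$. So $\nu^a$ is a state with field $y^a=-\ell(r-b)\sigma$. Theorem~\ref{thm:states} gives $\phi_E'(r)-\ell(r-b)\to0$. This function of $r$ is strictly decreasing and vanishes at $a$, so $r\to a$. The same theorem gives $\cF(\nu^a)\to\phi_E(a)$.

Now choose $T\le\bar T$ by (S6), so that $(0,\nu^aP_T)$ is a state. For $t\le T$, the mean of $\nu^aP_t$ is $r_t\sigma+o(1)$ with $r_t$ continuous, and $\cF(\nu^aP_t)\ge\phi_E(a)-o(1)$. Since $\phi_E(\pm r_-)<\phi_E(a)$, Lemma~\ref{lem:upper} shows that $r_t$ never equals $\pm r_-$. By Theorem~\ref{thm:states}, any limit point $r$ of $r_T$ satisfies $\phi_E'(r)=0$ and $\phi_E(r)\ge\phi_E(a)$. The only such point in $[-r_-,r_-]$ is $0$, and the only one in $[r_-,1)$ is $r_+$.
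\end{proof}

When $\phi_E'(a)=0$, Theorem~\ref{thm:states} gives $\|y^a\|\to0$, so $(0,\nu^a)$ is a state as well. Taking for $\sigma$ a maximizer of $H$ and $a=0$, we fix once and for all a state $(0,\nu_{\rm para})$ with mean $o(1)$.

\section{Spectral Gap Inequalities for Gibbs Measures}

The three lemmas of this section hold at every temperature. Let $\cE(g)=\int|\nabla_\cS g|^2d\pi$.

\begin{lem}\label{lem:BU}
Let $\mu_1,\dots,\mu_M$ be absolutely continuous probability measures on $\cS$. There is a Borel set $\Omega$ with $\mu_j(\Omega)=\frac12$ for all $j$ such that
\[
\lambda_M\ge N^{-2}\min_{x\in\cS}\ \max_{t\in\{1,\dots,N\}}P_t(x,\Omega).
\]
\end{lem}
\begin{proof}
The eigenfunctions for $\lambda_0,\dots,\lambda_M$ are real analytic, so every nonzero $\psi$ in their span has a null zero set. The map $\psi\mapsto(\mu_j(\psi>0)-\mu_j(\psi<0))_{j\le M}$ is therefore continuous and odd on the unit sphere of this span. By the Borsuk--Ulam theorem it has a zero $\psi$. As $\cE(\psi)=\cE(\psi_+)+\cE(\psi_-)$, after a change of sign we have $\cE(\psi_+)\le\lambda_M\int\psi_+^2d\pi$. Let $\Omega=\{\psi\le0\}$. For the stationary process $X$, reversibility gives
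\[
t\,\cE(\psi_+)\ge\tfrac12\E\big(\psi_+(X_0)-\psi_+(X_t)\big)^2\ge\int\psi_+(x)^2P_t(x,\Omega)\,d\pi(x).
\]
Sum over $t=1,\dots,N$.
\end{proof}

\begin{lem}\label{lem:cost}
Suppose $\pi(\Omega)\ge e^{-CN}$, and let $V_t=-\frac1N\log P_t(\cdot,\Omega)$. For $t\ge1$ and $s\ge0$:
\begin{enumerate}
\item $|V_t(x)-V_t(x')|\le C'\|x-x'\|$;
\item $\int V_{t+s}\,d\nu\le\int V_t\,d(\nu P_s)$;
\item $\int V_{t+s}\,d(\nu P_s)\le\int V_t\,d\nu+\cF(\nu P_s)-\cF(\nu)$ whenever $\cF(\nu)$ is finite.
\end{enumerate}
\end{lem}
\begin{proof}
We have $\min V_t\le C$, so (1) follows from (S5). Part (2) is Jensen's inequality.

For (3), start the process from $\nu$ and let $\varrho_x$ be the law of $X_0$ given $X_s=x$. By reversibility, $\varrho_x$ has density $\frac{d\nu}{d\pi}(\cdot)\big/\frac{d\nu P_s}{d\pi}(x)$ with respect to $P_s(x,\cdot)$. Hence
\[
\E\,\KL(\varrho_{X_s}|P_s(X_s,\cdot))=\KL(\nu|\pi)-\KL(\nu P_s|\pi)=N\big(\cF(\nu P_s)-\cF(\nu)\big).
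\]
The Gibbs variational principle gives $V_{t+s}(x)\le\int V_t\,d\varrho_x+N^{-1}\KL(\varrho_x|P_s(x,\cdot))$. Integrate against $\nu P_s$.
\end{proof}

\begin{lem}\label{lem:count}
Let $\Omega_1,\dots,\Omega_M$ be disjoint sets of positive measure, and let $\psi_j$ be Lipschitz functions with
\[
\psi_j=1\text{ on }\Omega_j,\qquad\int\psi_j^2d\pi\le A\,\pi(\Omega_j),\qquad\cE(\psi_j)\le\lambda\,\pi(\Omega_j)/4 .
\]
Then $\#\{k:\lambda_k\le\lambda\}\ge M/(4A)$.
\end{lem}
\begin{proof}
Work in $L^2(\pi)$, and let $\mathsf Q$ be the spectral projection onto $[0,\lambda]$. Then $\|(1-\mathsf Q)\psi_j\|_2^2\le\pi(\Omega_j)/4$, so $\langle\mathsf Q\mathbf 1_{\Omega_j},\psi_j\rangle\ge\pi(\Omega_j)/2$. It follows that $\|\mathsf Q\mathbf 1_{\Omega_j}\|_2^2\ge\pi(\Omega_j)/(4A)$. The functions $\mathbf 1_{\Omega_j}/\sqrt{\pi(\Omega_j)}$ are orthonormal, so $\tr\mathsf Q\ge M/(4A)$.
\end{proof}

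\section{Proof of Main Theorems}

\subsection{The Arrhenius Law}
Let $\beta<\beta_{SL}$. We first show that there are not too many small eigenvalues.

\begin{prop}\label{prop:few}
Almost surely the following holds for all $E>E_\infty$ with $E\ne E_0$, all $\eps>0$ and large $N$. We have $\lambda_M\ge e^{-N(\Gamma(E)+\eps)}$, with $M=1$ if $E>E_0$, and with some $M\le e^{N(\Theta(E)+\eps)}$ if $E<E_0$.
\end{prop}
\begin{proof}
For each $x\in\cS$, choose $T(x)\le\sqrt{\log N}$ by (S6), and set $\nu_x=\delta_xP_{T(x)}$ and $m_x=m(\nu_x)$. For every sequence $x$, the pair $(0,\nu_x)$ is a state. By Theorem~\ref{thm:states}, $\sup_x\|\nabla F(m_x)\|\to0$. Hence $m_x/\|m_x\|$ has spherical gradient $o(1)$ whenever $\|m_x\|$ is bounded below.

Fix $r_0>0$ with $\phi'_{E_0}<0$ on $(0,r_0]$. Call $x$ \emph{deep} if $\|m_x\|\ge r_0$ and $H(m_x/\|m_x\|)\ge NE$. For small $h>0$, take a maximal family $x_1,\dots,x_{M-1}$ of deep points whose means are $h$-separated. If $E>E_0$ the family is empty for large $N$. If $E<E_0$, group the means by their norms into intervals of length $h/2$. Within a group the directions are $h/2$-separated, so Lemma~\ref{lem:approx} gives $M\le e^{N\Theta(E)+o(N)}$.

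Put $\nu_j=\nu_{x_j}$ for $j<M$ and $\nu_M=\nu_{\rm para}$. Apply Lemma~\ref{lem:BU} to the measures $\nu_jP_1$. By (S3), the resulting set $\Omega$ has $\pi(\Omega)\ge e^{-CN}$, so Lemma~\ref{lem:cost} applies. We have $P_1(\cdot,\Omega)\ge\frac14$ on a set of $\nu_j$-measure at least $\frac14$. By Lemma~\ref{lem:cost}(1) and the Poincar\'e inequality for $\nu_j$,
\[
\max_j\int V_1\,d\nu_j\to0 .
\]
For a sequence $\nu$, let $\cV(\nu)$ be the infimum of $\limsup\int V_{t_N}d\nu$ over integer sequences $1\le t_N=O(\log N)$. Thus $\cV(\nu_j)=0$ along any sequence of indices $j$. By Lemma~\ref{lem:cost}(1), $|\cV(\nu)-\cV(\nu')|\le C\limsup W(\nu,\nu')$. In particular, two states whose means differ by $o(1)$ have the same value of $\cV$.

We claim that every sequence $x$ has a subsequence along which
\begin{equation}\label{eq:claim}
\cV(\delta_x)\le\cV(\nu_x)\le\max\{\Gamma(E),C\omega(h)\}.
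\end{equation}
The first inequality is Lemma~\ref{lem:cost}(2). If $x$ is deep, the second follows from \eqref{eq:modulus}. If $\|m_x\|\to0$, then $\cV(\nu_x)=\cV(\nu_{\rm para})=0$.

In the remaining case, $x$ is not deep, $\|m_x\|\to r>0$, and $\sigma=m_x/\|m_x\|$ satisfies \eqref{eq:crit} with some limit $E'\le E_0$. Since $\phi'_{E'}(r)=0$, we have $r>r_0$, and hence $E'\le E$. Moreover $r$ is one of the zeros $r_\pm$ of $\phi'_{E'}$. Take the states $\nu^a$ of Proposition~\ref{prop:ray}, so that $\cV(\nu_x)=\cV(\nu^r)$. Their fields are uniformly bounded for $a\le r_+$, so $a\mapsto\cV(\nu^a)$ is continuous on $[0,r_+]$ by \eqref{eq:modulus}.

For $0<a<r_-$, Lemma~\ref{lem:cost}(2) and Proposition~\ref{prop:ray} give
\[
\cV(\nu^a)\le\cV(\nu^aP_T)=\cV(\nu_{\rm para})=0 .
\]
By continuity, $\cV(\nu^{r_-})=0$. For $r_-<a<r_+$, Lemma~\ref{lem:cost}(3), Proposition~\ref{prop:ray} and Theorem~\ref{thm:states} give
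\[
\cV(\nu^{r_+})=\cV(\nu^aP_T)\le\cV(\nu^a)+\phi_{E'}(r_+)-\phi_{E'}(a).
\]
Letting $a\downarrow r_-$ yields $\cV(\nu^{r_+})\le\Gamma(E')\le\Gamma(E)$. This proves \eqref{eq:claim}.

Since the sequence $x$ was arbitrary, $\limsup_N\max_x\min_{1\le t\le N}V_t(x)\le\max\{\Gamma(E),C\omega(h)\}$. Take $h$ small and use Lemma~\ref{lem:BU}.
\end{proof}

We now construct the small eigenvalues.

\begin{prop}\label{prop:many}
Let $E<E_0$ with $\Gamma(E)>0$, and let $\eps>0$. With high probability over $J$,
\[
\#\{k:\lambda_k\le e^{-N(\Gamma(E)-\eps)}\}\ge e^{N(\Theta(E)-\eps)} .
\]
\end{prop}
\begin{proof}
Apply Lemma~\ref{lem:typical} to
\[
\mathcal B_\sigma=\big\{G:\ Y_\sigma(G)>e^{\eps'N}\ \text{ or }\ \|\nabla^2H_G(\sigma)\|_\op>p(E+E_\infty)/2\big\}.
\]
This set has exponentially small probability, by \eqref{eq:Y} and the tail bound for the norm of a GOE matrix. Letting $\eps'\to0$ slowly, we obtain w.h.p.\ a set $\mathcal C$ of $e^{N\Theta(E)-o(N)}$ critical points such that, uniformly on $\mathcal C$,
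\[
H(\sigma)/N\to E,\qquad Y_\sigma(J^\sigma)\le e^{o(N)},\qquad D(\sigma)\preceq-c .
\]
We work along those $N$ for which $\mathcal C$ exists. The last property and the bound on third derivatives show that $\mathcal C$ is $h$-separated for a constant $h>0$.

Let $\psi_\sigma$ be the function of $s=(x,\sigma)$ that is $0$ for $s\le r_-$, is $1$ for $s\ge r_-+1/N$, and is linear in between. By \eqref{eq:decomp} and the bound on $Y_\sigma$,
\[
Z\int\psi_\sigma^2d\pi\le e^{N\phi_E(r_+)+o(N)},\qquad Z\,\cE(\psi_\sigma)\le e^{N\phi_E(r_-)+o(N)} .
\]
The supports of these functions may overlap, so we use the dynamics to find disjoint cores. For an integer $T$, let $n_T(x)=m(\delta_xP_T)$ and
\[
\Omega_{\sigma,T}=\big\{x:\ (x,\sigma)>(r_-+r_+)/2,\ \ \|n_T(x)-r_+\sigma\|<r_+h/2\big\}.
\]
For fixed $T$, these sets are disjoint as $\sigma$ ranges over $\mathcal C$.

Take any sequence $\sigma\in\mathcal C$, and let $(0,\nu)$ be the state with mean $r_+\sigma+o(1)$ from Proposition~\ref{prop:ray}. Let $x\sim\nu$, and choose $T\le\bar T$ by (S6), where $\bar T\le\log N$ diverges slowly. As in Step~2 above, $n_T(x)$ is concentrated with mean $r_+\sigma+o(1)$, and $(0,\delta_xP_T)$ is a state in probability. By Theorem~\ref{thm:states} and Lemma~\ref{lem:rigid}, $\|n_T(x)-r_+\sigma\|\to0$ in probability. Thus $\nu(\Omega_{\sigma,T})\to1$. For any set $\Omega$, the Gibbs variational principle gives
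\[
N\cF(\nu)\le\nu(\Omega)\log Z[\Omega]+\nu(\Omega^c)\log Z[\Omega^c]+\log2 .
\]
Hence $Z[\Omega_{\sigma,T}]\ge e^{N\phi_E(r_+)-o(N)}$.

As the sequence was arbitrary, every $\sigma\in\mathcal C$ admits such a $T\le\log N$, with a uniform error term. At least a fraction $1/\log N$ of them share the same $T$. Apply Lemma~\ref{lem:count} to these, with $A=e^{o(N)}$ and $\lambda=e^{-N(\Gamma(E)-\eps)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For part (2), use Proposition~\ref{prop:few} with $E\uparrow E_a$ and Proposition~\ref{prop:many} with $E\downarrow E_a$. Both $\Gamma$ and $\Theta$ are continuous, and $\Gamma$ is strictly increasing at $E_a$.

For part (1), Proposition~\ref{prop:few} with $E\downarrow E_0$ gives $\lambda_1\ge e^{-N\Gamma(E_0)-o(N)}$. If $\Gamma(E_0)>0$, the reverse bound follows from part (2), since $\Theta(E_a)>0$ for every $a\in(0,\Gamma(E_0))$. If $\Gamma(E_0)=0$, testing with the coordinate functions gives $\lambda_1\le N/\tr\Cov\pi$. This is $O(1)$, because $\pi\le e^{CN}dV$ cannot concentrate on a small ball.
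\end{proof}

\subsection{Low Temperature}
From here on $\beta>0$ is arbitrary.

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:low}]
Choose a smooth $g$ with $0\le g'\le\beta$, with $g=0$ on $[-\eps,\infty)$, and with $g'=\beta$ on $(-\infty,-2\eps]$. Let $\tilde\lambda_1$ be the spectral gap for the potential $Ng(H/N)$. For large $N$, the difference of the two potentials has oscillation at most $N\beta(E_0+3\eps)$. By the Holley--Stroock perturbation bound, $\lambda_1\ge e^{-N\beta(E_0+3\eps)}\tilde\lambda_1$.

By Lemma~\ref{lem:hess}, $\tr\nabla^2H=o(N)$ uniformly on $\cS$, so $\Delta_\cS H=-pH+o(N)$. Let $X$ be the modified diffusion and $u_t=H(X_t)/N$. Since $g'\ge0$,
\[
du_t\ge(-pu_t-o(1))\,dt+d\mathcal M_t,
\]
where $\mathcal M$ is a martingale with $\langle\mathcal M\rangle_t\le Ct/N$. By Doob's inequality there is a constant $t_0$ such that, w.h.p.\ and uniformly in the starting point, $u_t>-\eps$ for all $t\in[t_0,\sqrt N]$.

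On this interval $X$ therefore agrees w.h.p.\ with a spherical Brownian motion. The latter mixes in time $O(\log N)$, by (S3) and the log-Sobolev inequality for $dV$. So the laws of $X_{\sqrt N}$ from any two starting points are within total variation distance $\frac12$, which gives $\tilde\lambda_1\ge(\log2)/\sqrt N$. Since $\eps$ is arbitrary, the bound follows.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:low}]
Here $C$ denotes absolute constants. Let $\ell=\log p$, and define $0<r_2<r_1$ by $1-r_1^2=1/(p\ell)$ and $1-r_2^2=2\ell/p$. Then $r_1^p\ge1-1/\ell$ and $r_2^p\le1/p$. The equation $\Theta(E_0)=0$ gives $E_0\sim\sqrt\ell$. Fix $E\in(E_\infty,E_0)$ close to $E_0$.

The canonical metric of $H_{J^\sigma}$ is at most $\sqrt N\min\{2,\sqrt p\,\|x-x'\|\}$, and the slice $\cS(\sigma,r_2)$ lies in a ball of radius $\sqrt{2\ell/p}$. By Dudley's bound, the expected maximum of $H_{J^\sigma}$ over this slice is at most $CN\sqrt{\log\ell}$. On the equator $\cS(\sigma,0)$, the process $H_{J^\sigma}$ is a pure $p$-spin model, with expected maximum $NE_0+o(N)$. Both maxima deviate from their means by a multiple of $N$ with exponentially small probability. So Lemma~\ref{lem:typical} and \eqref{eq:decomp} give w.h.p.\ two points $\sigma\perp\sigma'$ in $\cS$ with
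\[
H(\sigma)\ge NE,\qquad H(\sigma')\ge NE,\qquad\max_{\cS(\sigma,r_2)}H\le CN\sqrt{\log\ell}.
\]
Let $\psi$ be the function of $(x,\sigma)$ that increases linearly from $0$ to $1$ on $[r_2,r_2+1/N]$ and is constant on either side. Then
\[
\tfrac1N\log\big(Z\cE(\psi)\big)\le C\beta\sqrt{\log\ell}+\tfrac12\log(2\ell/p)+o(1).
\]

For fixed $\tau\in\cS$, the average of $H$ over $\cS(\tau,r_1)$, minus $r_1^pH(\tau)$, is a centered Gaussian whose variance is bounded in $N$. A union bound over a $1/N$-net shows that w.h.p.\ it is $o(N)$ for all $\tau$. Let $\Omega$ and $\Omega'$ be the bands of width $1/N$ around $\cS(\sigma,r_1)$ and $\cS(\sigma',r_1)$. By Jensen's inequality,
\[
\tfrac1N\log\min\{Z[\Omega],Z[\Omega']\}\ge\beta E(1-1/\ell)-\tfrac12\log(p\ell)-o(1).
\]
For large $p$ we have $\psi=1$ on $\Omega$ and $\psi=0$ on $\Omega'$, so $\Var_\pi\psi\ge\frac12\min\{\pi(\Omega),\pi(\Omega')\}$. Since $\lambda_1\le\cE(\psi)/\Var_\pi\psi$,
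\[
-\tfrac1N\log\lambda_1\ge\beta E(1-1/\ell)-C\beta\sqrt{\log\ell}-\tfrac12\log(2\ell^2)-o(1).
\]
As $E_0/\ell$ is bounded and $E$ may be taken within $1$ of $E_0$, this is the claimed bound.
\end{proof}

\end{document}
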